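\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\D}{{\partial}}
\newcommand{\CD}{{\C[\partial]}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\gc}{\mathit{gc}}
\newcommand{\oc}{\mathit{oc}}
\newcommand{\spc}{\mathit{spc}}
\newcommand{\Vir}{\mathit{Vir}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
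\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Simple Lie Conformal Algebras and Polynomial Growth]
{Simple Lie Conformal Algebras and Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I classify the simple Lie conformal algebras that have a Virasoro
element and are of polynomial growth with respect to its grading. They
form six series: three consist of vector fields, and three of matrix
differential operators.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper I determine which simple algebras can occur as the
singular part of an Operator Product Expansion, when the fields include
a Virasoro field and their number grows polynomially with the conformal
weight. A space $L$ of fields which is closed under differentiation and
under the expansions
\[
a(z)b(w)\sim\sum_{j\geq 0}\frac{(a_{(j)}b)(w)}{(z-w)^{j+1}}
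\]
is a Lie conformal algebra in the sense of Kac \cite{K1}. It is called
finite if it is finitely generated over $\CD$.

D'Andrea and Kac \cite{DK} proved that a finite simple Lie conformal
algebra is either the Virasoro algebra $\Vir$ or a current algebra.
D'Andrea \cite{D1,D2} proposed to study small vertex algebras by first
identifying their singular OPE, and carried this out for finite vertex
algebras by means of the list of \cite{DK}. The question motivating
\cite{D2} concerns all graded spaces of polynomial growth, and there no
such list was available. Classifying simple Lie conformal algebras of
finite growth is a problem of Kac \cite{K2}. It is the conformal
counterpart of the problem on graded Lie algebras solved by Mathieu
\cite{M}.

I solve this problem for algebras graded by a Virasoro element. Let $L$
be a simple Lie conformal algebra with a Virasoro element, let the
conformal weights be real, and assume that the dimension of the part of
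weight at most $n$ is bounded by a polynomial in $n$. Theorem
\ref{main} states that $L$ is isomorphic to one of
\[
\CC(W_n)',\quad \CC(S_n)',\quad \CC(K_n)',\qquad
\gc_{p,q},\quad \oc_{p,q},\quad \spc_{p,q},
\]
and that all of these occur. The first three series are built from
arbitrary, divergence-free and contact vector fields. They include
$\Vir$ and the classical algebra $w_{1+\infty}$. The last three consist
of matrix differential operators, and are the centreless algebras of
bilinear expressions in free fields. They include $W_{1+\infty}$ and
$W_\infty$. If all weights are at least one, only $\Vir$,
$w_{1+\infty}$ and the free field bilinears remain (Corollary
\ref{positive}). In particular, this gives the list of all simple linear
$W_\infty$-algebras of polynomial growth, up to central extension.

Finitely generated simple \emph{associative} conformal algebras of
linear growth are known, by work of Retakh \cite{R}, Zelmanov \cite{Z}
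and Kolesnikov \cite{Ko}. In the Lie case, the algebras of differential
operators above belong to the families of Boyallian, Kac and Liberati
\cite{BKL}; see also \cite{XuX}. The closest earlier classifications
assume much of the structure. De Sole and Kac \cite{DSK} treat
irreducible subalgebras of $\gc_N$ normalized by the
$\mathfrak{sl}_2$-part of a scalar Virasoro element, and Zelmanov
\cite{Z} treats simple irreducible ones containing the currents of
$\mathfrak{sl}_2$. Su and Yue \cite{SY} and M.~Xu \cite{XuM} study
classes of filtered or graded algebras with components of rank one; it
is shown in \cite{SY} that $w_{1+\infty}$ embeds in no $\gc_N$. Here I
assume neither a representation, nor finite generation, nor a bound on
the degree of growth. The Virasoro element, however, is used throughout,
and I make no claim about algebras without one.

Section \ref{generalities} fixes notation and describes the six series.
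Section \ref{growth} contains the only use of the polynomial bound. A
dimension count shows that a product of sufficiently many fields at
distinct points acts as zero on a large part of $L$. From this I obtain
an approximate associative envelope of $L$ (Proposition
\ref{approximate}). The count is modelled on Joseph's proof of
Bernstein's inequality, see \cite{KL}.

In Section \ref{virasoro} I study the operators
$(t_1-t_2)^K\omega(t_1)\omega(t_2)$, where $\omega$ is the Virasoro
field. They are the differentiators of Billig and Futorny \cite{BF}.
Either their images escape to infinite weight with $K$, or they keep
reaching a fixed weight (Proposition \ref{alternative}). The two lemmas
of that section are variants of Grozman's bound on the order of
invariant bilinear operators \cite{Gr} and of homology computations of
Feigin and Fuchs \cite{FF}.

Section \ref{fields} deals with the first case. The annihilation algebra
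then has a subalgebra of finite codimension, so that the theory of
Cartan and Guillemin applies, as it does in \cite{DK}. Section
\ref{operators} deals with the second case, where $L$ turns out to be
closed under the Jordan triple product of an associative envelope. This
produces a finite module and identifies $L$. The conclusions are drawn
in Section \ref{conclusion}.

\section{Generalities on Lie conformal algebras}\label{generalities}

\subsection{Virasoro elements and growth}

I refer to \cite{K1,DK} for Lie conformal algebras over $\C$ and their
modules, and write $[a_\lambda b]=\sum_j\lambda^j a_{(j)}b/j!$.
Skew-symmetry reads
\begin{equation}\label{skew}
a_{(j)}b=-\sum_{i\geq0}(-1)^{j+i}\frac{\D^i}{i!}\,(b_{(j+i)}a).
\end{equation}
Torsion elements of a module are killed by the $\lambda$-action
\cite{DK}. In particular, a simple Lie conformal algebra is
torsion-free.

\begin{defn}
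An element $\omega\in L$ is a \emph{Virasoro element} if
$[\omega_\lambda\omega]=(\D+2\lambda)\omega$, $\omega_{(0)}=\D$, and
$\omega_{(1)}$ is diagonalizable. The eigenvalues of $\omega_{(1)}$ are
the \emph{weights}, and $L_\Delta$ are its eigenspaces. The pair
$(L,\omega)$ has \emph{polynomial growth} if the weights are real and,
for some integer $d$, the space
$L_{\leq n}=\bigoplus_{\Delta\leq n}L_\Delta$ has dimension at most
$n^d$ for all $n\geq2$.
\end{defn}

Except in Sections \ref{exfields} and \ref{exoperators}, $L$ is simple
and $(L,\omega)$ has polynomial growth. There are finitely many weights
below any bound, so $L$ is a free $\CD$-module with a homogeneous basis.
If $a,b$ have weights $\Delta,\Delta'$, then $a_{(j)}b$ has weight
$\Delta+\Delta'-j-1$. Fix an integer $w_0\geq2$ such that all weights
are at least $-w_0$. Then
\begin{equation}\label{order}
a_{(j)}b=0\qquad\text{for } a,b\in L_{\leq w},\quad w\geq w_0,\quad j\geq3w.
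\end{equation}

\subsection{The annihilation algebra}

For a $\CD$-module $M$, let $\A(M)$ be spanned by symbols $v[f]$,
bilinear in $v\in M$ and $f\in\C[t]$, subject to $(\D v)[f]=-v[f']$. The
formula
\begin{equation}\label{bracket}
[a[f],b[g]]=\sum_{j\geq0}\frac1{j!}\,(a_{(j)}b)[f^{(j)}g]
\end{equation}
makes $\A=\A(L)$ a Lie algebra, and similarly defines an action on
$\A(M)$ when $M$ is a module. I denote by $U$ the enveloping algebra of
$\A$. On an $L$-module, $a[t^j]$ acts as $a_{(j)}$.

Put $e=\omega[1]$, $h=\omega[t]$ and $D=\ad e$, so that $Da[f]=-a[f']$.
Eigenvalues of $\ad h$ are called \emph{degrees}. If $a\in L_\Delta$,
then $a[t^j]$ has degree $\Delta-1-j$. The ideals of $L$ are exactly its
$\A$-submodules. Formula \eqref{bracket} is inverted by
\begin{equation}\label{inverse}
(xb)[f]=\sum_{m\geq0}\frac1{m!}\,[D^mx,\,b[t^mf]],\qquad x\in\A,\ b\in L.
\end{equation}
Since $L=[L,L]$, it follows that $\A$ is perfect. Hence an extension of
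trivial $\A$-modules is trivial.

Given a word $\ba=a_1\cdots a_k$ in elements of $L$, define
$\ba[F]\in U$, linearly in the \emph{test function}
$F\in\C[t_1,\dots,t_k]$, by
\[
\ba[f_1(t_1)\cdots f_k(t_k)]=a_1[f_1]\cdots a_k[f_k].
\]
I write $a(s)$ for a letter $a$ whose variable is $s$. By
\eqref{bracket}, the commutator of adjacent letters $a(s)$, $b(t)$ is
the sum over $j$ of the letters $(a_{(j)}b)(t)$, with test functions
$\D_s^jF|_{s=t}/j!$. I also write
\[
t_{12}=t_1-t_2,\qquad \delta=\prod_{i<j}(t_i-t_j).
\]

\subsection{Separation of points}

Divide $\{1,\dots,k\}$ into $r$ non-empty blocks, and mark one index in
each. Let $\delta_*$ be the product of the differences of the $r$ marked
variables. Call a map $\pi:\{1,\dots,k\}\to\{1,\dots,r\}$ \emph{good} if
its fibres are the blocks. For $N\geq1$, let $I_\pi$ be the ideal
generated by the $(t_i-t_j)^N$ with $\pi(i)=\pi(j)$ and $i,j$
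consecutive in their fibre.

\begin{lemma}\label{separation}
There is a homogeneous polynomial $\Theta$, of the same degree as
$\delta_*^{2k^3N}$, such that $\Theta\equiv\delta_*^{2k^3N}\bmod I_\pi$
if $\pi$ is good, and $\Theta\in I_\pi$ otherwise.
\end{lemma}
\begin{proof}
The ideal $\fp_\pi=(t_i-t_j:\pi(i)=\pi(j))$ satisfies
$\fp_\pi^{kN}\subset I_\pi$. It is the same ideal $\fp$ for all good
$\pi$. Let $Q$ be the product of the $t_i-t_j$ over pairs $i<j$ in
different blocks. If $\pi$ is not good, then it identifies such a pair,
so $Q\in\fp_\pi$. Modulo $\fp$, the polynomial $Q$ divides
$\delta_*^{k^2}$. Thus $\delta_*^{k^2}=QR+y$, with $R$ and $y\in\fp$
homogeneous. Expand $(QR+y)^{2kN}$, and let $\Theta$ be the sum of the
terms in which $QR$ has exponent at least $kN$.
\end{proof}

The lemma is used as follows. Let $\A$ act through a sum
$\rho_1+\dots+\rho_r$ of commuting actions. Then $\ba[F]$ acts as
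$\sum_\pi\ba_\pi[F]$, where in $\ba_\pi$ the letter $a_i$ acts through
$\rho_{\pi(i)}$. If every $\rho_m$ kills all $(a_ia_j)[t_{12}^NG]$, then
$\ba_\pi[I_\pi]=0$. Therefore
\begin{equation}\label{separate}
\ba[\Theta G]\quad\text{acts as}\quad
\sum_{\pi\text{ good}}\ba_\pi[\delta_*^{2k^3N}G].
\end{equation}

\subsection{Algebras of vector fields}\label{exfields}

Let $t,x_1,\dots,x_{n-1}$ be coordinates on $\C^n$. Let $W_n$ be the Lie
algebra of polynomial vector fields and, for $n\geq2$, let $S_n$ be that
of divergence-free ones. For odd $n\geq3$, name the coordinates
$t,p,u,y_i,z_i$, and let $K_n$ consist of the fields preserving
\begin{equation}\label{contact}
\alpha=du+p\,dt+\sum_i y_i\,dz_i
\end{equation}
up to a factor. These Lie algebras are simple and contain $e=-\D_t$.

If $\fs$ is one of them, let $\CC(\fs)$ be the space of all maps
$c:\C[t]\to\fs$ of the form
\begin{equation}\label{vectorfield}
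c[f]=\sum_k f^{(k)}(t)X_k,
\end{equation}
where the sum is finite and the polynomial vector fields $X_k$ have
coefficients independent of $t$. The rule $(\D c)[f]=-c[f']$ and formula
\eqref{bracket} determine a Lie conformal algebra structure on
$\CC(\fs)$. Let $\CC(\fs)'$ be its derived algebra.

\begin{lemma}\label{examples}
$\CC(\fs)'$ is simple, and has a Virasoro element for which it is of
polynomial growth.
\end{lemma}
\begin{proof}
The values $c[f]$ span $\fs$. This is clear for $W_n$. The algebra $S_n$
is spanned by the fields $(\D_iF)\D_j-(\D_jF)\D_i$, and $K_n$ by the
contact fields $X_F$ with $\alpha(X_F)=F$; in both cases we may take
$F=f(t)G(x)$. By \eqref{inverse}, $c_{(j)}$ depends only on the vector
field $c[t^j]$. Hence $\fs$ acts on $\CC(\fs)$, and
$\CC(\fs)'=\fs\,\CC(\fs)=\fs\,\CC(\fs)'$. The values of $\CC(\fs)'$ span
$[\fs,\fs]=\fs$. So the values of a non-zero ideal of $\CC(\fs)'$ span a
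non-zero ideal of $\fs$, and the ideal contains $\fs\,\CC(\fs)'$.

For $W_n$ take $\omega[f]=-f\D_t+f'\sum_i\mu_ix_i\D_{x_i}$ with all
$\mu_i>0$. For $S_n$ require also $\sum\mu_i=1$. For $K_n$ take the
contact prolongation of such a field in the variables $t,u,z_i$, with
$\mu=2$ for $u$ and $\mu=1$ for the $z_i$. In all cases the coordinates
other than $t$ have positive degree, so the growth is polynomial.
\end{proof}

\begin{ex}
One has $\CC(W_1)'=\Vir$. The algebra $\CC(S_2)'=w_{1+\infty}$ is freely
generated over $\CD$ by elements $J^k$, $k\geq0$, which correspond to
the Hamiltonians $f(t)x^k$. They satisfy
$[J^k{}_\lambda J^l]=(k\D+(k+l)\lambda)J^{k+l-1}$.
\end{ex}

\subsection{Algebras of differential operators}\label{exoperators}

Let $M$ be the space of columns $\C[x]^N$, with $\D=x$, and $M^\vee$ the
space of rows $\C[y]^N$, with $\D=-y$. I identify $\gc_N=\gc(M)$ with
the space $M\otimes M^\vee$ of $N\times N$ matrices $a(x,y)$, acting on
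$M$ and $M^\vee$ by
\begin{equation}\label{actions}
a_\lambda v=a(x,x+\lambda)\,v(x+\lambda),\qquad
a_\lambda n=-n(y-\lambda)\,a(y-\lambda,y).
\end{equation}
The adjoint action is the tensor product action. More precisely, the two
summands of $[a_\lambda b]_\mu=a_\lambda b_{\mu-\lambda}
-b_{\mu-\lambda}a_\lambda$ are the actions of $a_\lambda$ on the two
tensor factors of $b$.

Put $a^\dagger(x,y)=a(-y,-x)^T$. Let $I_m$ be the identity matrix and,
for even $m$, let $J_m$ be the standard skew-symmetric one. For
$p+q=N\geq1$, define
\begin{align*}
\gc_{p,q}&=\{a(x,y)P(y)\}, & P&=I_p\oplus yI_q,\\
\oc_{p,q}&=\{a(x,y)P(y): a^\dagger=-a\}, & P&=I_p\oplus yJ_q\quad(q\text{ even}),\\
\spc_{p,q}&=\{a(x,y)P(y): a^\dagger=a\}, & P&=J_p\oplus yI_q\quad(p\text{ even}).
\end{align*}
These are instances of the simple algebras $\gc_{N,P}$, $\oc_{N,P}$,
$\spc_{N,P}$ of \cite[Section 6]{BKL}. Each contains the Virasoro
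element $\frac12(x+y)I_p\oplus yI_q$. For this element all weights are
at least one, and $\dim L_{\leq n}=O(n^2)$.

\section{Polynomial growth and locality}\label{growth}

\subsection{Products of fields at distinct points}

Say that $(P_k)$ holds if, for every $\varepsilon>0$, there are positive
integers $K\leq\varepsilon n$ such that $\omega^k[\delta^KG]$ kills
$L_{\leq n}$ for all $G\in\C[t_1,\dots,t_k]$. Note that $(P_1)$ is
false.

\begin{prop}\label{count}
$(P_k)$ holds for $k=2d+1$.
\end{prop}
\begin{proof}
Let $R$ be the ring of symmetric polynomials in $t_1,\dots,t_k$. Let
$E_n$ be the space of $F\in R$ such that $\omega^k[F]L_{\leq n}=0$, and
let $E^\circ_n$ be the largest ideal of $R$ inside $E_n$. Each
$\omega^k[F]$ maps $L_{\leq n}$ to $L_{\leq n+k}$, so $E_n$ has
codimension at most $(n+k)^{2d}$. Put $m=\lceil n^{1-1/(2k)}\rceil$. The
symmetric polynomials of degree at most $m$ form a space whose dimension
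is of order $n^{2d+1/2}$. So for large $n$ there is a non-zero
$F\in E_n$ of degree at most $m$.

The commutator with $\omega[g]$ acts on test functions by
\begin{equation}\label{testaction}
\sum_i\bigl(g'(t_i)-g(t_i)\D_i\bigr),
\end{equation}
and maps $E_n$ to $E_{n-1}$. This is a sum of $k$ commuting actions. In
each of them a direct computation shows that $\omega^2[t_{12}^3G]$ acts
as zero, and that $\omega^2[t_{12}^2g(t_2)]$ acts as multiplication by
$-4g$. Apply \eqref{separate} to the word $\omega^{2k}$, divided into
$k$ consecutive pairs. We find an even number $N$, depending only on
$k$, such that multiplication by any element of $\delta^NR$ is a
combination of products of $2k$ operators \eqref{testaction}. Hence
$\delta^NF\in E^\circ_{n-2k}$.

By the Leibniz rule, the derivations $\sum_ig(t_i)\D_i$ map $E^\circ_n$
to $E^\circ_{n-1}$. Write $R=\C[p_1,\dots,p_k]$, with $p_j$ the power
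sums. The derivations with $g=1,t,\dots,t^{k-1}$ have determinant
$k!\,\delta^2$ in the basis $\D/\D p_j$. So $\delta^2\D/\D p_j$ maps
$E^\circ_n$ to $E^\circ_{n-1}$. Consequently $\delta^{2i}G\in E^\circ_n$
implies $\delta^{2i+2}\,\D G/\D p_j\in E^\circ_{n-1}$. At most $m$
differentiations turn $F$ into a non-zero constant, whence
$\delta^{N+2m}\in E^\circ_{n-2k-m}$.

Finally, the letters $\omega$ commute when the test function is
divisible by $\delta^2$. So $\omega^k[\delta^{N+2m}G]$ does not change
if $G$ is symmetrized, and it kills $L_{\leq n-2k-m}$ for every $G$.
Since $m/n\to0$, we are done.
\end{proof}

\begin{lemma}\label{replace}
After enlarging $w_0$, there is an integer $c=c(k)$ with the following
property. Suppose that $\omega^k[\delta^KG]$ kills $L_{\leq n}$ for all
$G$. If $w\geq w_0$ is an integer and $a_1,\dots,a_k\in L_{\leq w}$,
then $\ba[\delta^{K+cw}G]$ kills $L_{\leq n-cw}$ for all $G$.
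\end{lemma}
\begin{proof}
Let $a_1,\dots,a_k,b\in L_{\leq w}$, and suppose that all
$\ba[\delta^MG]$ kill $L_{\leq n}$. I claim that $a_i$ may be replaced
by $(a_i)_{(j)}b$, if $M$ is replaced by $M+6w$ and $n$ by $n-w$.

Let $\tilde\delta$ be $\delta$ with a new variable $s$ in place of
$t_i$. Since $\tilde\delta\equiv\delta$ modulo $t_i-s$, we have
$\tilde\delta^{M+3w}\equiv\delta^MQ$ modulo $(t_i-s)^{3w}$, for some
$Q$. Take the commutator of $\ba$ with $b(s)$, with test function
$(t_i-s)^j\delta^MQ\,\tilde\delta^{3w}G$, where $G$ does not involve
$t_i$. It kills $L_{\leq n-w}$. By \eqref{order} only the letter $a_i$
contributes, and it gives the letter $((a_i)_{(j)}b)(s)$ with test
function $\tilde\delta^{M+6w}G$. This proves the claim.

If $b$ has weight $\Delta\neq0$, then $b=\omega_{(1)}b/\Delta$ is
reached from $\omega$ in one such step. The elements reached in finitely
many steps span an ideal, hence all of $L$. So a basis of the
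finite-dimensional space $L_0$ is reached in a bounded number of steps,
using finitely many elements. Enlarge $w_0$ so that these lie in
$L_{\leq w_0}$.
\end{proof}

\subsection{An approximate associative envelope}

Let $r\geq1$ be minimal such that $(P_{r+1})$ holds, and put $c=c(r+1)$.
Let $\F$ be the tensor algebra of $L\otimes\C[t]$. I keep the notation
$a[f]$ and $\ba[F]$ in $\F$. Let $I(K,w,l)\subset\F$ be spanned by the
elements $p\,\rho\,q$, where $p$ and $q$ are products of at most $l$
generators $a[f]$ with $a\in L_{\leq w}$, and $\rho$ is one of the
following:
\begin{itemize}
\item[(R1)] $(\D a)[f]+a[f']$, with $a\in L_{\leq w}$;
\item[(R2)] $a[f]b[g]-b[g]a[f]-\sum_j(a_{(j)}b)[f^{(j)}g]/j!$, with
$a,b\in L_{\leq w}$;
\item[(R3)] $(ab)[t_{12}^{K+cv}G]$, with $a,b\in L_{\leq v}$ and $v$ an
integer, $w_0\leq v\leq w$.
\end{itemize}
Relations (R1) and (R2) define $U$. Relation (R3) is the locality
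relation of an associative conformal algebra. The next statement says
that $L$ survives all its consequences of moderate size.

\begin{prop}\label{approximate}
There are sequences of positive integers $K_\nu$, $k_\nu$, with
$k_\nu/K_\nu\to\infty$, such that for every positive integer $C$ we have
$\omega[t]\notin I(K_\nu,Ck_\nu,C)$ for all large $\nu$.
\end{prop}

\begin{lemma}\label{descent}
Suppose that all $\omega^{r+1}[\delta^KG]$ kill $L_{\leq n}$, and that
$\omega[t]\in I(K,w,l)$ with $w\geq\max(K,w_0)$. Then all
$\omega^r[\delta^{Cw}G]$ kill $L_{\leq n-Cw}$, for an integer $C$ which
is independent of $K$, $w$ and $n$.
\end{lemma}
\begin{proof}
The idea is to place $r$ fields $\omega$ at points $x_1,\dots,x_r$, and
to let $\F$ act near $x_1$ only. Put
\[
w'=(l+2)w,\qquad M=(c+4)w',\qquad \Pi(t)=\prod_j(t-x_j),
\]
and let $\delta=\delta(x_1,\dots,x_r)$. The polynomial
$Q(t)=\prod_{j>1}(t-x_j)$ satisfies
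$Q(x_1)^{2M}\in(Q(t)^M,(t-x_1)^M)$. So there is
$\chi\in\delta^{-2M}\C[x,t]$ with
\[
\chi\equiv1\bmod(t-x_1)^M,\qquad\chi\equiv0\bmod(t-x_j)^M\quad(j>1).
\]
Define a homomorphism $\sigma:\F\to U\otimes\C[x,\delta^{-1}]$ by
$\sigma(a[f])=a[\chi\cdot f(t-x_1)]$. Fix $G\in\C[x]$ and put
$M'=(4l+5)M$. If $y\in\F$ has length at most $2l+2$, then
$\delta^{M'}G\,\sigma(y)=\sum_iy_i\otimes G_i$ with all $G_i$
polynomials divisible by $\delta^M$. Set
\[
\Lambda(y)=\sum_i\omega^r[G_i]\,y_i,\qquad
\Lambda'(y)=\sum_iy_i\,\omega^r[G_i].
\]
By \eqref{order}, for $a\in L_{\leq w}$ the element $\sigma(a[f])$
commutes with the letters $\omega(x_j)$, $j>1$. Its commutator with a
letter $b(x_1)$, $b\in L_{\leq w'}$, is $(a[f]b)(x_1)$. In particular,
\begin{equation}\label{difference}
\Lambda'(\omega[t])-\Lambda(\omega[t])=2\,\omega^r[\delta^{M'}G].
\end{equation}
It is therefore enough to show that $\Lambda(p\rho q)$ and
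$\Lambda'(p\rho q)$ kill $L_{\leq n'}$, where $n'=n-(c+1)w'-r$.

Let $\rho$ be of type (R1) or (R2). The congruences for $\chi$ and
\eqref{order} show that $\sigma(\rho)$ is a sum of terms $a[g]$, with
$a\in L_{\leq2w}$ and $g$ divisible by $\Pi^{M-3w}$. Move the letters
$\omega(x_j)$ across $\sigma(p)$, or across $\sigma(q)$, until they are
next to $a(t)$. In doing so $\omega(x_1)$ may be replaced by some
$b(x_1)$ with $b\in L_{\leq w'}$. Every term now contains $r+1$ adjacent
letters from $L_{\leq w'}$, with variables $t,x_1,\dots,x_r$. Its test
function is divisible by $(\delta\,\Pi)^{M-3w}$, and
$M-3w\geq K+cw'$. The letters further to the right raise weights by at
most $w'+r$. By Lemma \ref{replace}, the term kills $L_{\leq n'}$.

Let $\rho$ be of type (R3), with letters $a(t_1)b(t_2)$. Move only
$\omega(x_2),\dots,\omega(x_r)$ next to them. This again gives $r+1$
adjacent letters, now from $L_{\leq v}$. The factors
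$t_{12}^{K+cv}$, $\chi(t_1)\chi(t_2)$ and $\delta^M$ make the test
function divisible by the $(K+cv)$-th power of every difference of their
variables. Lemma \ref{replace} applies once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approximate}]
Choose $K_\nu,n_\nu$ as in $(P_{r+1})$, with $K_\nu/n_\nu\to0$. Fix
$C\geq w_0$. If $\omega[t]\in I(K_\nu,CK_\nu,C)$ for infinitely many
$\nu$, then Lemma \ref{descent} gives $(P_r)$, which is false. We may
thus choose integers $C_\nu\to\infty$ so slowly that
$\omega[t]\notin I(K_\nu,C_\nu^2K_\nu,C_\nu^2)$ for large $\nu$. Put
$k_\nu=C_\nu K_\nu$.
\end{proof}

\section{Adjoint action of the Virasoro element}\label{virasoro}

For $K\geq2$, let $\fn_K\subset\A$ be spanned by the $\omega[t^m]$ with
$m\geq K$. A linear or bilinear form \emph{has degree $\theta$} if it
vanishes in every total degree other than $\theta$.

\subsection{Invariant forms}

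\begin{lemma}\label{bounded}
Let $M_1,M_2$ be $\Vir$-modules on which $\omega_{(0)}=\D$ and
$\omega_{(1)}$ is diagonalizable with real eigenvalues. Let $\beta$ be
an $\fn_K$-invariant bilinear form of degree $\theta$ on
$\A(M_1)\times\A(M_2)$. Let $v_i\in M_i$ have weight $\Delta_i$ and be
killed by $\fn_K$. If
\[
\Delta_1+\Delta_2\geq8K+2|\theta|+5,
\]
then $\beta(v_1[f],v_2[g])=0$ for all $f,g$.
\end{lemma}
\begin{proof}
The space $V_i\subset M_i$ of vectors killed by $\fn_K$ is stable under
$\omega_{(j)}$ for $j\geq1$. Define $\beta(v;F)$, for
$v\in V_1\otimes V_2$ and $F\in\C[t_1,t_2]$, by
$\beta(v_1\otimes v_2;f(t_1)g(t_2))=\beta(v_1[f],v_2[g])$. We may take
$v=v_1\otimes v_2$ and $F$ homogeneous, with
$\Delta_1+\Delta_2=\deg F+\theta+2$. Invariance says that, for every
polynomial $\Phi(s,t_1,t_2)$ divisible by $s^K$,
\begin{equation}\label{invariance}
\sum_{i=1,2}\Bigl(-\beta\bigl(v;\D_i(\Phi|_{s=t_i})\bigr)
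+\sum_{1\leq j<K}\frac1{j!}\,
\beta\bigl(\omega_{(j)}^{(i)}v;\D_s^j\Phi|_{s=t_i}\bigr)\Bigr)=0,
\end{equation}
where $\omega^{(i)}_{(j)}$ acts on the $i$-th factor.

I first show that $\beta(v;F)=0$ for all $v$, whenever $t_{12}^{2K}$
divides $F$ and $\deg F\geq7K+|\theta|+3$. Here $\Delta_1+\Delta_2>0$,
so by symmetry we may assume $\Delta_1\neq0$. The polynomial
$(t_1t_{12})^{2K}$ lies in the ideal $(s^K(s-t_2)^K,(s-t_1)^K)$. So we
may choose $\Phi$ divisible by $s^K(s-t_2)^K$ and congruent to
$(s-t_1)(t_1t_{12})^{2K}G$ modulo $(s-t_1)^K$. Likewise we may choose
$\Phi$ divisible by $s^K(s-t_1)^K$ and congruent to $(t_2t_{12})^{2K}G$
modulo $(s-t_2)^K$. For every $G(t_1,t_2)$, these choices give
\[
\Delta_1\,\beta\bigl(v;(t_1t_{12})^{2K}G\bigr)=0,\qquad
\beta\bigl(v;\D_2((t_2t_{12})^{2K}G)\bigr)=0.
\]
Put $Q_i=t_{12}^{2K}t_1^it_2^{m-i}$, where $m\geq5K$. The first equation
gives $\beta(v;Q_i)=0$ for $i\geq2K$. The second gives the same for
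$i<2K$ by descending induction, because
\[
\D_2(t_{12}Q_i)=-(2K+1+m-i)Q_i+(m-i)Q_{i+1}.
\]

It remains to treat $F=t_1^p(t_2-t_1)^k$, with $k<2K$ and
$\deg F\geq8K+|\theta|+3$. Since $p\geq4K$, we have
$t_1^p\in(s^K,(s-t_1)^{3K})$. So there is a homogeneous $\Phi$,
divisible by $s^K$, which differs from $(s-t_1)F$ by a multiple of
$(s-t_1)^{3K+1}$. By the previous paragraph, this difference contributes
nothing to \eqref{invariance}. What is left is
$(\Delta_1+\Delta_2-k-1)\beta(v;F)=0$, and $\Delta_1+\Delta_2>2K$.
\end{proof}

Let $\A^{\leq w}$ be spanned by the $a[f]$ with $a\in L_{\leq w}$, and
define $\A^{<w}$ similarly. These spaces are stable under all
$\ad\omega[g]$.

\begin{lemma}\label{extension}
Let $w\geq\max(2,\,4K+\theta+3)$. Every $\fn_K$-invariant linear form
$\xi$ of degree $\theta$ on $\A^{\leq w}$ extends to such a form on
$\A$.
\end{lemma}
\begin{proof}
It is enough to extend $\xi$ from $\A^{<\Delta}$ to $\A^{\leq\Delta}$,
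for each weight $\Delta>w$. As $L$ is free, $\A^{\leq\Delta}$ is the
direct sum of $\A^{<\Delta}$ and of copies $b[\C[t]]$ of $\C[t]$, one
for each generator $b$ of weight $\Delta$. Modulo $\A^{<\Delta}$ we have
\[
[\omega[g],b[f]]\equiv b[\kappa(g(s)f(t))],\qquad
\kappa\Phi=\Delta\,\D_s\Phi|_{s=t}-\D_t(\Phi|_{s=t}).
\]
Extend $\xi$ in any way to a form of degree $\theta$, and define
$\gamma$ on $s^K\C[s,t]$ by $\gamma(g(s)f(t))=\xi([\omega[g],b[f]])$. We
want $\gamma=0$. The form $\gamma$ is supported on polynomials of degree
$\ell=\Delta-\theta>4K+3$, and we may assume that $\ell$ is an integer.
Changing the value of $\xi$ on $b[t^{\ell-1}]$, we can arrange that
\begin{equation}\label{normalize}
\gamma\bigl(s^{2K}(s-t)t^{\ell-2K-1}\bigr)=0.
\end{equation}

Let $\Psi(s_1,s_2,t)$ be divisible by $(s_1s_2)^K$. The Jacobi identity
and the invariance of $\xi$ on $\A^{<\Delta}$ give
\begin{equation}\label{cocycle}
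\gamma\bigl((\D_{s_1}-\D_{s_2})\Psi|_{s_1=s_2=s}\bigr)
=\gamma(\kappa_2\Psi)-\gamma(\kappa_1\Psi),
\end{equation}
where $\kappa_i$ is $\kappa$ applied to the variables $s_i,t$. Take
$\Psi=(s_1s_2)^p(s_1-t)^i(s_2-t)^kt^q$. The left side of
\eqref{cocycle} is then $(i-k)\gamma(s^{2p}(s-t)^{i+k-1}t^q)$.

For $p=K$, $i=2$ and $k\geq3$ the right side vanishes. Thus $\gamma$
kills the ideal generated by $s^{2K}(s-t)^4$. Now let $k=3,2,1,0$ in
turn, and suppose that $\gamma$ kills the ideal generated by
$s^{2K}(s-t)^{k+1}$. Then $\gamma_k=\gamma(s^p(s-t)^kt^{\ell-p-k})$ does
not depend on $p\geq2K$. For $k=3,2$, the choice $p=2K$, $i=1$ gives
$(1-k)\gamma_k=-\Delta\gamma_k$. For $k=1$ we use \eqref{normalize}. For
$k=0$, the choice $p=2K$, $i=1$ gives
$\gamma_0=\gamma_0-\Delta\gamma_0$. Since $\Delta>2$, each $\gamma_k$ is
zero. So $\gamma$ kills $s^{2K}\C[s,t]$.

Finally let $K\leq m<2K$, and take $\Psi=s_1^ms_2^{m'}t^{\ell+1-m-m'}$
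with $m'=2K$ or $2K+1$. Then \eqref{cocycle} becomes
$(\Delta m'+m-\ell-1)\,\gamma(s^mt^{\ell-m})=0$. The coefficient is
non-zero for one of the two values of $m'$.
\end{proof}

\subsection{An alternative}

Let $Y(K,w)$ be the $\CD$-submodule of $L$ generated by all elements
$\omega^2[t_{12}^KG]\,b$ with $b\in L_{\leq w}$, and let
$Y(K)=\bigcup_wY(K,w)$. The operators \eqref{testaction} preserve the
ideal $(t_{12}^K)$, so these are $\Vir$-submodules of $L$. From
\eqref{skew} and $\omega[g]\D=\D\omega[g]+\omega[g']$ we get
\[
\omega[g]\,(b_{(j)}\omega)=(-1)^{j+1}\sum_{i\geq0}\frac{(-\D)^i}{i!}\,
\omega^2[g(t_{12})\,t_2^{i+j}]\,b.
\]
Therefore
\begin{equation}\label{generators}
\fn_K\,\A^{\leq w}\,\omega\subset Y(K,w).
\end{equation}
For a linear form $\phi$ on $L$, define $\xi_\phi(x)=\phi(x\omega)$,
$x\in\A$. Since $\fn_K\omega=0$, it follows from \eqref{generators} that
$\xi_\phi$ is $\fn_K$-invariant on $\A^{\leq w}$ whenever $\phi$ kills
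$Y(K,w)$.

\begin{prop}\label{alternative}
One of the following holds.
\begin{itemize}
\item[(I)] For every $n$ there is $K$ such that $Y(K)\cap L_{\leq n}=0$.
\item[(II)] There is $n$ such that $Y(K,5K)\cap L_{\leq n}\neq0$ for all
large $K$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that (II) fails, and let $n\geq0$. Choose $K\geq n+3$ with
$Y(K,5K)\cap L_{\leq n+1}=0$. I claim that $Y(2K)\cap L_{\leq n}=0$.

Let $\phi$ be a linear form on $L$ supported in one weight, at most
$n+1$. Then $\xi_\phi$ has degree at most $n-1$ and is $\fn_K$-invariant
on $\A^{\leq5K}$. By Lemma \ref{extension}, its restriction to
$\A^{\leq5K}$ extends to an $\fn_K$-invariant form $\xi$ on $\A$. If
$i+j\geq2K$, then $\omega[t^i]\omega[t^j]\in\fn_KU$. So $\xi$ kills the
image of the adjoint action of every $\omega^2[t_{12}^{2K}G]$. These
elements span a $D$-stable space, and \eqref{inverse} gives
$\xi(z[f])=0$ for all $z\in Y(2K)$.

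If moreover $z\in L_{\leq n}$, then $\phi(z[f]\omega)=\xi(z[f])=0$. As
$\phi$ and $f$ are arbitrary, $[z_\lambda\omega]=0$. Hence
$\D z=\omega_{(0)}z=0$, and $z=0$.
\end{proof}

\section{Realization by vector fields}\label{fields}

The aim of this section is to prove

\begin{thm}\label{cartan}
In case (I), $L$ is isomorphic to $\CC(W_n)'$, $\CC(S_n)'$ or
$\CC(K_n)'$. The isomorphism can be chosen so that
$h=-t\D_t+\sum_i\mu_ix_i\D_{x_i}$ with all $\mu_i>0$.
\end{thm}

\subsection{A subalgebra of finite codimension}

\begin{lemma}\label{open}
In case (I), $\A$ has a proper graded subalgebra $\fp$ of finite
codimension such that, for every $a\in L$, $a[t^m]\in\fp$ for large $m$.
\end{lemma}
\begin{proof}
Let $\phi$ be supported on $L_2$, with $\phi(\omega)\neq0$. Choose
$K\geq2$ with $Y(K)\cap L_{\leq2}=0$. The form
$\beta(x,y)=\xi_\phi([x,y])$ has degree $0$ and is $\fn_K$-invariant. It
is non-zero because $\A$ is perfect. So its radical $\fp$ is a proper
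graded subalgebra.

Choose $K'\geq K$ such that all weights of $Y=Y(K')$ exceed $8K+5+w_0$.
I claim that $\beta(y[f],b[g])=0$ for all $y\in Y$ and $b\in L$. If not,
take a homogeneous counterexample with the weight $\Delta_1$ of $y$
minimal, and then with the weight $\Delta_2$ of $b$ minimal. Then
$\beta$ induces a form on $\A(M_1)\times\A(M_2)$, for the $\Vir$-modules
\[
M_1=\CD Y_{\leq\Delta_1}/\CD Y_{<\Delta_1},\qquad
M_2=\CD L_{\leq\Delta_2}/\CD L_{<\Delta_2}.
\]
The classes of $y$ and $b$ are killed by $\fn_2$. This contradicts Lemma
\ref{bounded}.

Thus $\beta$ descends to $\A(L/Y)$. The graded space $V=\A\omega+L_0$
generates $L$ over $\CD$, as one sees by applying \eqref{skew} to
$\omega_{(1)}b$. By \eqref{generators}, its image in $L/Y$ is killed by
$\fn_{K''}$ for some $K''\geq K'$. Lemma \ref{bounded} now shows that
$v[f]\in\fp$ for all $f$, if $v\in V$ has large weight. The remaining
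homogeneous elements of $V$ span a finite-dimensional space. If $v,v'$
are among them and $m$ is large, then $\beta(v[t^m],v'[g])=0$ for all
$g$, by degree. Both assertions follow.
\end{proof}

\subsection{The completion}

I use two classical facts on linearly compact Lie algebras; see
\cite{G1,G2}, and the accounts in \cite{BDK,CK}.
\begin{itemize}
\item If such an algebra has an open subalgebra containing no non-zero
ideal, then it has a finite Jordan--H\"older series. In particular, if
it is non-zero, it has a non-zero quotient by a closed ideal which is
abelian or simple.
\item An infinite-dimensional simple one is the algebra of all formal
vector fields in finitely many variables, or of those preserving a
volume form, a symplectic form or a contact structure. The fields
vanishing at the origin form its unique maximal open subalgebra.
\end{itemize}

Put $\fp_{-1}=\A$, $\fp_0=\fp$ and
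$\fp_{i+1}=\{x\in\fp_i:[x,\A]\subset\fp_i\}$ for $i\geq0$. For $i\geq0$
these are graded ideals of $\fp$, and $\fp_i/\fp_{i+1}$ embeds in
$\Hom(\A/\fp,\fp_{i-1}/\fp_i)$. By induction and \eqref{bracket}, each
$\fp_i$ has finite codimension and contains $a[t^m]$ for large $m$. The
first fact applies to $\varprojlim\A/\fp_i$. As $\A$ is perfect, we
obtain a simple linearly compact Lie algebra $\G$, and a homomorphism
$\A\to\G$ with dense image, under which $a[t^m]\to0$ as $m\to\infty$. I
use the same names for elements of $\A$ and for their images.

The algebra $\G$ is infinite-dimensional. Otherwise the kernel would
contain each $a[t^m]$ with $m$ large, and being $D$-stable it would be
all of $\A$. Since $L$ is simple, $a\in L$ is determined by the map
$f\mapsto a[f]\in\G$, and I identify the two. Let $\G_\theta$ be the
part of $\G$ of degree $\theta$.

\begin{lemma}\label{closed}
Let $x\in\G_\theta$ and $b\in L_\Delta$. Then the right side of
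\eqref{inverse} converges, and defines an element
$xb\in L_{\Delta+\theta}$. If $\theta\neq0$, the centralizer of $e$ in
$\G_\theta$ embeds in $L_{\theta+2}$.
\end{lemma}
\begin{proof}
Since $b[t^mf]\to0$ and $[\A,\fp_{i+1}]\subset\fp_i$, the series
converges uniformly in $x$. So its sum is continuous in $x$. The degree
$\theta$ part of $\A$ has dense image in $\G_\theta$. The space
$L_{\Delta+\theta}$ is finite-dimensional, hence closed under pointwise
convergence. This proves the first statement. If $[e,x]=0$, then
$(x\omega)[t]=[x,h]=-\theta x$, which proves the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cartan}]
Realize $\G$ by formal vector fields in $n$ variables, and let $\fm$ be
the subalgebra of fields vanishing at the origin.

For large $i$, the element $h$ and the closure of the image of $\fp_i$
span a proper open subalgebra. Hence $h\in\fm$. The operator $\ad h$ is
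semisimple, with real eigenvalues, on the finite-dimensional quotients
of $\G$ by graded open subspaces. So the nilpotent part of the
derivation $h$ commutes with $\G$. It vanishes at the origin and $\G$ is
transitive, so it is zero. Next, $e\notin\fm$: otherwise $D$ would act
on $\G/\fm$ both surjectively and nilpotently, as it is surjective on
$\A$ and raises degrees.

We can therefore rectify $e$. Since $[h,e]=e$, the functions killed by
$e$ form an $h$-stable ring, and we can choose coordinates
$t,x_1,\dots,x_{n-1}$ with
\[
e=-\D_t,\qquad h=-t\D_t+\sum_i\mu_ix_i\D_{x_i},\qquad\mu_i\in\mathbb R.
\]
In the contact case, we can also choose a contact form $\alpha$ which is
independent of $t$ and homogeneous, say of degree $\mu_0$.

For each $i$, the centralizer of $e$ contains linearly independent
elements of degrees $1+m\mu_i$, $m\geq0$. For arbitrary or
volume-preserving fields take $x_i^me$. In the symplectic and contact
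cases multiply the generating function of $e$ by $x_i^m$. The weights of
$L$ are bounded below and $\dim L_3<\infty$, so Lemma \ref{closed}
forces $\mu_i>0$.

An invariant volume form is independent of $t$ and has degree $0$. Hence
it is a constant multiple of $dt\,dx_1\cdots dx_{n-1}$, and
$\sum\mu_i=1$. An invariant symplectic form pairs, at the origin,
coordinates of opposite degrees. Only $t$ has negative degree, so $n=2$,
and this is the volume-preserving case.

In the contact case $\mu_0$ is the degree of a coordinate, because
$\alpha$ does not vanish at the origin. If $\mu_0=-1$, then $\alpha$ is
a multiple of $dt$, which is impossible. So $\mu_0>0$, and we may take
$\alpha=du$ at the origin, with $u$ one of the $x_i$. At the origin
$d\alpha$ pairs the other coordinates, the degrees in each pair adding
up to $\mu_0$. The partner $p$ of $t$ has degree $\mu_0+1$, and the
remaining coordinates have degrees strictly between $0$ and $\mu_0$. By
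homogeneity $\alpha=du+A\,dt+\alpha'$, where $\alpha'$ involves only the
remaining coordinates. By non-degeneracy, $A$ can replace $p$ as a
coordinate, and $d\alpha'$ is symplectic. The homogeneous Darboux
theorem and a change of $u$ bring $\alpha$ to the form \eqref{contact}.

In all cases, then, the polynomial fields in $\G$ form one of the
algebras $\fs$ of Section \ref{exfields}. Let $a\in L_\Delta$. Since
$[\D_t,a[f]]=a[f']$, formula \eqref{vectorfield} holds for $a$, where
$k!\,X_k$ is obtained by setting $t=0$ in the coefficients of $a[t^k]$.
The field $X_k$ has degree $\Delta-1-k$. As all $\mu_i>0$, it is
polynomial, and it vanishes for large $k$. So $L$ is a subalgebra of
$\CC(\fs)$.

If $c\in\CC(\fs)$, then $c[t^j]$ is a finite sum of homogeneous elements
of $\G$. By Lemma \ref{closed}, $L$ is an ideal of $\CC(\fs)$. It
contains $\D c=\omega_{(0)}c$, hence all coefficients of
$[\D c_\lambda c']=-\lambda[c_\lambda c']$. Thus
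$\CC(\fs)'\subset L$, and equality holds because $L=[L,L]$.
\end{proof}

\section{Realization by differential operators}\label{operators}

The aim of this section is to prove

\begin{thm}\label{classical}
In case (II), $L$ is isomorphic to $\gc_{p,q}$, $\oc_{p,q}$ or
$\spc_{p,q}$.
\end{thm}

\subsection{Left and right multiplication}

Let $B$ be $\F$ or a quotient of $U$. A \emph{field} with values in $B$
is a linear map $x:\C[t]\to B$. Every $b\in L$ gives the field
$f\mapsto b[f]$. Define two commuting actions of $\F$ on fields by
\begin{align*}
(a[g]^{(1)}x)[f]&=\sum_m\frac{(-1)^m}{m!}\,a[g^{(m)}]\,x[t^mf],\\
(a[g]^{(2)}x)[f]&=-\sum_m\frac{(-1)^m}{m!}\,x[t^mf]\,a[g^{(m)}].
\end{align*}
In other words, one places $a(s)$ to the left or to the right of $x(t)$,
with test function $g(s-t)f(t)$. Modulo (R2), the sum of the two actions
on the field $b$ is the field $a[g]b$; this is \eqref{inverse}. If
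$B=U/J$, both are actions of $U$, and
\begin{equation}\label{left}
(u^{(1)}x)[f]=\sum_m\frac1{m!}\,D^m(u)\,x[t^mf].
\end{equation}
As $D$ is inner, the first action factors through $B$. If $h\notin J$,
then $L$ embeds in the space of fields, by simplicity.

\begin{prop}\label{triple}
In case (II) there are a two-sided ideal $J\subset U$ with $h\notin J$,
and a non-zero homogeneous $z\in L$, such that the $U/J$-valued field
\[
(u^{(1)}v^{(2)}+v^{(1)}u^{(2)})\,z
\]
belongs to $L$ for all $u,v\in U$.
\end{prop}
\begin{proof}
Take $K_\nu,k_\nu$ from Proposition \ref{approximate}. For large $\nu$,
let $z_\nu$ be a non-zero element of minimal weight in
$Y(k_\nu,5k_\nu)$. By (II) its weight takes finitely many values, and
passing to a subsequence we may take it constant. By minimality
\[
z_\nu=\sum_j\omega^2[t_{12}^{k_\nu}G_j]\,b_j,\qquad b_j\in L_{\leq5k_\nu},
\]
where $G_j$ and $b_j$ are homogeneous and all summands have the same
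weight.

Fix $u=\bu[F_1]$ and $v=\bv[F_2]$ in $\F$, where the words $\bu,\bv$
have homogeneous letters and $F_1,F_2$ are monomials. For $\F$-valued
fields, write $\equiv$ if the difference takes values in
$I(K_\nu,Ck_\nu,C)$, with $C$ depending only on $u$ and $v$. All words
below have bounded length, and all letters have weight $O(k_\nu)$. So
each use of (R2) or (R3) is such a congruence.

Let $\Phi_j(t_1,t_2)$ be the sum of $t_{12}^{k_\nu}G_j$ and its image
under the exchange of $t_1$ and $t_2$. Expand $z_\nu$ by (R2). The terms
having both letters $\omega$ on the same side of $b_j$ vanish by (R3),
when $\nu$ is large. So
$z_\nu\equiv\sum_j(\omega^{(1)}\omega^{(2)})[\Phi_j]\,b_j$. Since
$\Phi_j$ is symmetric,
\begin{multline}\label{twosides}
(u^{(1)}v^{(2)}+v^{(1)}u^{(2)})\,z_\nu\\
\equiv\sum_j\bigl((\bu\omega)^{(1)}(\bv\omega)^{(2)}
+(\bu\omega)^{(2)}(\bv\omega)^{(1)}\bigr)[F_1F_2\Phi_j]\,b_j.
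\end{multline}
Divide the word $\bu\omega\bv\omega$ into the blocks $\bu\omega$ and
$\bv\omega$, and mark the last letter of each. By (R3), the hypothesis
of \eqref{separate} holds up to congruence, with $N=K_\nu+O(1)$. As
$k_\nu/K_\nu\to\infty$, for large $\nu$ each $\Phi_j$ is divisible by
the power of $t_{12}$ required there. Hence the right side of
\eqref{twosides} is congruent to the field of an element
\[
c_\nu=\sum_j(\bu\omega\bv\omega)[\Psi_j]\,b_j\in L,
\]
with $\Psi_j$ homogeneous of the same degree as $F_1F_2\Phi_j$. The
weight of $c_\nu$ is that of $z_\nu$ plus the degrees of $u$ and $v$. It
does not depend on $\nu$.

Now let $\KK$ be the ultrapower of $\C$ for a non-principal ultrafilter
on the set of indices $\nu$. Weight spaces are finite-dimensional, so
the sequences $(z_\nu)$ and $(c_\nu)$ define elements of $L\otimes\KK$,
and the first is non-zero. An element $y\in\F\otimes\KK$ is represented
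by a sequence $(y_\nu)$ in a finite-dimensional subspace of $\F$. Let
$J$ consist of those $y$ such that, for some $C$, we have
$y_\nu\in I(K_\nu,Ck_\nu,C)$ for almost all $\nu$. This is a two-sided
ideal which contains the defining relations of $U\otimes\KK$. By
Proposition \ref{approximate}, it does not contain $h$. This proves the
statement for $L\otimes\KK$.

The pair $(L,\omega)$ and its grading are defined over a countable
subfield of $\C$. Both $\C$ and $\KK$ are algebraically closed and have
the cardinality of the continuum, so they are isomorphic over that
subfield. Such an isomorphism carries $L\otimes\KK$ to $L$, and the
statement follows.
\end{proof}

\subsection{A finite module}

Fix $J$ and $z$ as in Proposition \ref{triple}, and put $B=U/J$. The
algebra $U\otimes U$ acts on $B$-valued fields. Let $X^+$ and $X^-$ be
the spaces obtained by applying to $z$ all symmetric and all
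antisymmetric tensors respectively, and let $X=X^++X^-$. The space $X^+$
is a non-zero $\A$-submodule of $L$. Hence $X^+=L$, and
\begin{equation}\label{symmetric}
(u^{(1)}v^{(2)}+v^{(1)}u^{(2)})\,L\subset L\qquad\text{for all }u,v\in U.
\end{equation}
For $a\in\A$, put $a^\pm=a^{(1)}\pm a^{(2)}$. The spaces $X^\pm$ are
graded by the eigenvalues of $h^+$, and $a^-X^-\subset L$.

\begin{lemma}\label{smallX}
The eigenspaces $X_\Delta$ of $h^+$ are finite-dimensional, and vanish
for $\Delta<-w_0-1$.
\end{lemma}
\begin{proof}
Every $x\in X$ satisfies $D(x[f])=-x[f']$, because $z$ does and both
actions preserve this property. So $(e^+x)[f]=-x[f']$, and $e^+$ is
injective on $X$. Since $[h^-,e^-]=e^+$, the map $x\mapsto(e^-x,h^-x)$
embeds $X^-_\Delta$ in $L_{\Delta+1}\oplus L_\Delta$.
\end{proof}

\begin{lemma}\label{finitemodule}
$L$ has a non-trivial irreducible module $M$, free of finite rank over
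$\CD$, on which $J$ acts as zero, $e$ acts as $\D$, and $h$ is
diagonalizable.
\end{lemma}
\begin{proof}
The operator $h^{(2)}$ preserves each $X_\Delta$ and commutes with the
first action. So $X$ has a filtration, stable under the first action,
whose quotients embed in eigenspaces of $h^{(2)}$. If the first action
were trivial on all these eigenspaces, it would be trivial on $X$. Then
all products $a[g]b[f]$ would vanish in $B$, and so would
$h\in[\A,\A]$. Hence there is an eigenspace $S$ of $h^{(2)}$ on which
the first action is non-trivial.

Regard $S$ as a $B$-module through this action. On $S$, the element $h$
differs from $h^+$ by a scalar. By Lemma \ref{smallX}, it has
finite-dimensional eigenspaces, and every vector is killed by $a[t^m]$
for large $m$. So $S$ is an $L$-module with $\D=e$. I claim that it is
finite.

Since $\omega\in X_2$, there is a non-zero polynomial $Q$ with
$Q(h)^{(1)}\omega=0$. Fix $s\in S$ and put
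$\eta[f]=\sum_j(-e)^j\omega[t^jf]s/j!$. As $D=\ad e$, formula
\eqref{left} gives
\begin{equation}\label{expand}
(u^{(1)}\omega)[f]\,s=\sum_i\frac{e^i}{i!}\,u\,\eta[t^if],\qquad u\in U.
\end{equation}
Take $u=Q(h)$. Since $\eta[t^m]=0$ for large $m$, descending induction
shows that $Q(h)\eta[t^m]=0$ for all $m$. Now take $u=1$ and $f=t$ in
\eqref{expand}. We find that $hs\in\CD\ker Q(h)$. So $S$ is generated
over $\CD$ by the finite-dimensional space $\ker Q(h)+\ker h$.

Among the non-trivial subquotients of $S$, choose one of minimal rank.
Its quotient $M_0$ by its torsion is still non-trivial. The quotient of
$M_0$ by a non-zero submodule has smaller rank, so it is trivial. Thus
every non-zero submodule contains $M=\A M_0$, and $M$ has the required
properties.
\end{proof}

\subsection{Matrix form}

\begin{proof}[Proof of Theorem \ref{classical}]
Choose a basis of $M$ consisting of eigenvectors of $h$, with
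eigenvalues $h_1,\dots,h_N$. Then $L\subset\gc_N=M\otimes M^\vee$. On
$M^\vee$ the element $e$ acts as $\D$, and the dual basis has
eigenvalues $1-h_i$.

A non-zero submodule of $M^\vee$ has full rank, since its annihilator in
$M$ is a submodule. The quotient by it is torsion, so it contains
$T=\A M^\vee$. Hence $T$ is irreducible. It is spanned over $\C[y]$ by
the rows of a matrix $P(y)$ with $\det P\neq0$. By \eqref{actions}, for
$a\in L$ the rows of $a(y-\lambda,y)$ lie in $T[\lambda]$. So
\[
L\subset M\otimes T=\{a(x,y)P(y)\}.
\]
Both $e$ and $h$ kill $M^\vee/T$. In particular $yP(y)^{-1}$ is
polynomial.

As $M$ is a $B$-module, \eqref{symmetric} says that $L$ is stable under
all operators $u\otimes v+v\otimes u$ on $M\otimes T$. The $U$-modules
$M$ and $T$ are irreducible and of countable dimension. So their
endomorphisms are scalar, and the Jacobson density theorem applies.

Suppose first that $M\not\simeq T$. Write $z=\sum_im_i\otimes n_i$, with
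the $m_i$ independent and $n_1\neq0$. Given $m\in M$ and $n\in T$,
choose $u$ sending $m_1$ to $m$ and killing the other $m_i$ and all the
$n_i$. Choose $v$ with $vn_1=n$. Then
$(u\otimes v+v\otimes u)z=m\otimes n$, so $L=M\otimes T$. Changing the
bases of $M$ and $T$ brings $P$ to its Smith form $I_p\oplus yI_q$. Thus
$L\simeq\gc_{p,q}$.

Suppose now that $\iota:M\to T$ is an isomorphism. It commutes with $e$,
so we may choose $P$ with $\iota(m)=m(-y)^TP(y)$. Identify $M\otimes T$
with $M\otimes M$; the flip becomes $aP\mapsto a^\dagger P$. By density,
$L\cap(E\otimes E)$ is a $GL(E)$-submodule for every finite-dimensional
$E\subset M$. So $L$ contains the symmetric or the exterior square of
$M$, and equals it by simplicity. Hence
\[
L=\{aP:a^\dagger=-\epsilon a\},\qquad\epsilon=\pm1.
\]
The equivariance of $\iota$ under $aP\in L$ reads
$P(-x)^Ta^\dagger=-P(x)a$. Taking for $a$ the identity, or $x+y$ times
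the identity, gives $P^*=\epsilon P$, where $P^*(y)=P(-y)^T$.

It remains to normalize $P$ under changes of basis $P\mapsto Q^*PQ$. As
$\iota$ commutes with $h$, the entry $P_{ij}$ is a scalar multiple of
$y^{h_i+h_j-1}$. Choose the homogeneous basis so that
$P(0)=P_0\oplus0$, with $P_0$ invertible of size $p$. The upper left
block of $P$ is $P_0(1+Z)$, where $Z(0)=0$ and $Z_{ij}$ is a scalar
multiple of $y^{h_j-h_i}$. So $Z$ is nilpotent, and $Z^*P_0=P_0Z$. The
change of basis $(1+Z)^{-1/2}$ turns this block into $P_0$, and we can
then clear the off-diagonal blocks. These changes are homogeneous, and
the lower right block still vanishes at $y=0$.

The corresponding dual basis vectors are therefore non-zero in
$M^\vee/T$. Since $h$ kills this quotient, they have $h_i=1$. Thus
$P=P_0\oplus yP_1$, where $P_0,P_1$ are constant and invertible,
$P_0^T=\epsilon P_0$ and $P_1^T=-\epsilon P_1$. A constant change of
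basis gives $L\simeq\oc_{p,q}$ if $\epsilon=1$, and $L\simeq\spc_{p,q}$
if $\epsilon=-1$.
\end{proof}

\section{Simple Lie conformal algebras of polynomial growth}\label{conclusion}

We can now state the classification.

\begin{thm}\label{main}
A simple Lie conformal algebra has a Virasoro element for which it is of
polynomial growth if and only if it is isomorphic to one of the
following:
\begin{itemize}
\item $\CC(W_n)'$ with $n\geq1$, $\CC(S_n)'$ with $n\geq2$, or
$\CC(K_n)'$ with $n\geq3$ odd;
\item $\gc_{p,q}$, $\oc_{p,q}$ with $q$ even, or $\spc_{p,q}$ with $p$
even, where $p+q\geq1$.
\end{itemize}
\end{thm}
\begin{proof}
The algebras in the list have the required properties, by Lemma
\ref{examples} and Section \ref{exoperators}. The converse follows from
Proposition \ref{alternative} and Theorems \ref{cartan} and
\ref{classical}.
\end{proof}

\begin{cor}\label{positive}
Let $L$ be simple, let $(L,\omega)$ have polynomial growth, and suppose
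that all weights are at least one. Then $L$ is isomorphic to $\Vir$,
$w_{1+\infty}$, $\gc_{p,q}$, $\oc_{p,q}$ or $\spc_{p,q}$, and all of
these occur. In particular $\dim L_{\leq n}=O(n^2)$.
\end{cor}
\begin{proof}
Use the coordinates of Theorem \ref{cartan}. In $\CC(W_n)'$ with
$n\geq2$, the element $f\mapsto f\D_{x_1}=[\D_{x_1},fx_1\D_{x_1}]$ has
weight $1-\mu_1<1$. The same element lies in $\CC(S_n)'$ for $n\geq3$,
because $f\D_{x_1}=[\D_{x_2},fx_2\D_{x_1}]$. In $\CC(K_n)'$, the element
$f\mapsto X_f=[\D_u,X_{fu}]$ has weight $1-\mu_0<1$. This leaves the
algebras in the statement. For the Virasoro elements of Sections
\ref{exfields} and \ref{exoperators}, their weights are at least one.

For $w_{1+\infty}$ we have $\mu_1=1$, so there is one generator in each
positive integer weight. In the last three series $L$ is a graded
subspace of $M\otimes M^\vee$, with $M$ finite. The bound on dimensions
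follows.
\end{proof}

Thus, among simple singular OPEs of polynomial growth that contain a
Virasoro field and no field of weight below one, only $\Vir$ and
$w_{1+\infty}$ are not algebras of bilinears in free fields.

\end{document}
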